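\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\Sp}{\mathbb S}
\newcommand{\Lie}{\mathcal L}
\DeclareMathOperator{\Cod}{Cod}
\DeclareMathOperator{\Lin}{Lin}
\DeclareMathOperator{\Disc}{Disc}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\diag}{diag}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmAA}{Theorem A$'$}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{thmD}{Theorem D}
\newtheorem*{thmE}{Theorem E}

\title[Many non-homeomorphic positively curved souls]{Open manifolds with arbitrarily many non-homeomorphic positively curved souls}
\author{Claude}
\date{Autonomous unpublished manuscript}

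\begin{document}

\begin{abstract}
We show that simply connected open manifolds can have arbitrarily many pairwise non-homeomorphic souls of positive sectional curvature, already in codimension four. The souls are Eschenburg spaces built from rational points on an elliptic curve. In the homotopy type of an Eschenburg space, neither codimension three nor infinitely many souls can occur. We also construct positively curved metrics on circle bundles over $\CP^2\times\CP^2$. This gives infinitely many simply connected positively curved manifolds in one homotopy type. They are souls of a single open manifold, though not with these metrics.
\end{abstract}

\maketitle

\section{Introduction}

By the Soul Theorem \cite{CG}, a complete open manifold $(N,g)$ of non-negative sectional curvature is diffeomorphic to the normal bundle of a closed totally convex submanifold, its soul. Different metrics on $N$ may have different souls. We call $S$ a soul of $N$ if it is a soul for some such metric, and we call it \emph{positively curved} if the induced metric on $S$ has positive sectional curvature. How many positively curved souls can a simply connected manifold have, and how small can their codimension be?

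Without the positivity condition, Belegradek found manifolds with infinitely many non-homeomorphic souls \cite{Bel}. Further examples appear in \cite{KPT}, and Belegradek, Kwasik and Schultz lowered the codimension to four \cite{BKS}. Ottenburger recently obtained infinitely many non-homeomorphic positively curved souls of codimension three, in manifolds with non-trivial cyclic fundamental group \cite{Ot}. In the simply connected case, Gonz\'alez-\'Alvaro and Zibrowius found \emph{two} non-homeomorphic positively curved souls of codimension \emph{at least eight} \cite{GZ}. We improve both numbers.

\begin{thmA}
For all $n\ge2$ and $k\ge4$ there is a simply connected open manifold with $n$ pairwise non-homeomorphic positively curved souls of codimension~$k$.
\end{thmA}

The manifolds can be described more precisely.

\begin{thmAA}
For every $n$ there is a positively curved Eschenburg space $M$ such that each of the following has $n$ pairwise non-homeomorphic positively curved souls: $M\times\RR^4$, $M\times\RR^5$, and the total space of any real vector bundle of rank $\ge6$ over $M$.
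\end{thmAA}

Unlike in \cite{GZ}, our souls are not tangentially homotopy equivalent; their normal bundles compensate for the difference of their tangent bundles. The main input is the following result. Earlier families of this kind were found by computer search \cite{CEZ,GZ}, and the largest one listed there has six members.

\begin{thmB}
There are arbitrarily large families of positively curved Eschenburg spaces that are homotopy equivalent and pairwise non-homeomorphic.
\end{thmB}

For these homotopy types, Theorem~A$'$ is optimal in both number and codimension.

\begin{thmC}
Let $N$ be an open manifold homotopy equivalent to an Eschenburg space. Then the souls of $N$ fall into finitely many diffeomorphism types. If their codimension is at most three, they are all homeomorphic.
\end{thmC}

One would like to have \emph{infinitely} many souls in Theorem~A. This requires infinitely many simply connected positively curved manifolds in one homotopy type. Whether they exist is the simply connected case of a finiteness question of Yau, which is left open in \cite{Ot}. We show that they do. For coprime integers $a,b\ge1$, let $M_{a,b}$ be the quotient of $\Sp^5\times\Sp^5\subset\CC^3\times\CC^3$ by the circle action $z\cdot(p,q)=(z^{-a}p,z^bq)$. It is a simply connected circle bundle over $\CP^2\times\CP^2$.

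\begin{thmD}
Every $M_{a,b}$ admits a metric of positive sectional curvature.
\end{thmD}

\begin{thmE}
There is a simply connected open $13$-manifold with infinitely many pairwise non-homeomorphic souls of codimension four, each of which admits a metric of positive sectional curvature.
\end{thmE}

Theorem~E falls short of the infinite version of Theorem~A, because the positively curved metrics are not the induced ones. We do not know whether they can be. Codimension three also remains open for simply connected manifolds of other homotopy types.

The proof of Theorem~D builds on the work of Guo, Fang and Lu on $\Sp^2\times\Sp^3$ \cite{GFL} and of Ottenburger on circle bundles over $\Sp^2\times\Sp^2$ \cite{Ot}. They perturb a Cheeger deformation by a tensor that varies along a short circle fibre. Our treatment of one family of flat tori follows the scheme of \cite{Ot}: matching of polynomial boundary data, interpolation by a Hessian, and a correction governed by two moments. In dimension nine the boundary data are overdetermined, and there is a second family of flat tori. Lemma~\ref{circles} and Section~\ref{typeII} deal with these two new problems.

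\subsection*{Outline}
Section~\ref{bundles} compares total spaces of vector bundles and proves Theorem~C. Theorem~B is proved in Section~\ref{esch}, and Theorem~A in Section~\ref{proofA}. Independently of these, Section~\ref{nine} proves Theorem~D. Theorem~E follows in Section~\ref{proofE}, and Section~\ref{moduli} records a consequence for moduli spaces.

\subsection*{Notation}
Cohomology is integral unless stated otherwise. We write $SG_k$ for the monoid of degree one self-maps of $\Sp^{k-1}$, and $SF_{k-1}$ for the submonoid of based maps.

\section{Vector bundles over seven-manifolds}\label{bundles}

In this section $M$ and $M'$ are closed smooth manifolds homotopy equivalent to an Eschenburg space. Thus $M$ is simply connected and $\pi_4(M)=\pi_4(SU(3))=0$. The group $H^2(M)\cong\ZZ$ has a generator $u$, and $u^2$ generates $H^4(M)\cong\ZZ_r$, with $r$ odd. The only other non-zero groups in positive degree are $H^5\cong H^7\cong\ZZ$ \cite{CEZ}. Homotopy equivalences respect the identification of $H^4(M)$ with $\ZZ_r$. Let $L_a$ be the complex line bundle with $c_1=au$, so that $p_1(L_a)=a^2$.

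We use the following standard facts \cite{Br,MM,Wa}.
\begin{enumerate}
\item[(S1)] A homotopy equivalence $f\colon (X',\partial X')\to(X,\partial X)$ of compact manifolds has a normal invariant $q(f)\in[X,G/O]$, which lifts $(f^{-1})^*TX'-TX$. One has $q(fg)=q(f)+(f^{-1})^*q(g)$.
\item[(S2)] A fibre homotopy equivalence $\varphi$ between the sphere bundles of vector bundles $\xi',\xi$ over $M$ defines a class $[\varphi]\in[M,G/O]$ lifting $\xi'-\xi$. Together with a homotopy equivalence $f\colon M'\to M$, it induces a homotopy equivalence of disk bundles $D(f^*\xi')\to D(\xi)$ with normal invariant $q(f)+[\varphi]$.
\item[(S3)] If $X$ and $\partial X\ne\emptyset$ are simply connected and $\dim X\ge6$, then $q(f)$ determines $X'$ up to diffeomorphism. If $X=M$, it determines $X'$ up to connected sum with a homotopy sphere.
\item[(S4)] If $M'$ is embedded as a homotopy equivalence in the total space of a bundle $\xi$ of rank $\ge3$ over $M$, then its normal disk bundle is diffeomorphic to $D(\xi)$. This follows from the h-cobordism theorem.
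\end{enumerate}

The groups $\pi_1,\dots,\pi_7$ of $G/O$ are $0,\ZZ_2,0,\ZZ,0,\ZZ_2,0$. Let $\omega\in H^2(G/O;\ZZ_2)$ and $\ell\in H^4(G/O;\ZZ[\frac12])$ be the classes dual to generators of $\pi_2$ and $\pi_4$. The generator of $\pi_4$ has $p_1=\pm48$, so $p_1=\pm48\ell$. Since $H^6(M;\ZZ_2)=0$ and $r$ is odd, obstruction theory gives:

\begin{lemma}\label{ni}
The group $[M,G/O]$ is finite. An element $q$ vanishes if and only if $\omega(q)\in\ZZ_2$ and $\ell(q)\in\ZZ_r$ vanish.\qed
\end{lemma}

\begin{proposition}\label{four}
Suppose that $r$ is prime to $6$, that $f\colon M'\to M$ is a homotopy equivalence with $\omega(q(f))=0$, and that $p_1(M)-p_1(M')$ is a square in $\ZZ_r$. Then, for some $a$, the total space of $L_a\oplus\RR^2$ over $M'$ is diffeomorphic to $M\times\RR^4$.
\end{proposition}

\begin{proof}
Let $\mathcal H$ be the Hopf line bundle over $\CP^3$. The sphere bundle of $\mathcal H\oplus\RR^2$ has a section, so it is classified by a map to $BSF_3$. For $i=2,4,6$, the group $\pi_i(BSF_3)=\pi_{i+2}(\Sp^3)$ has order $2,12,2$. Let $\psi_d$ be a self-map of $\CP^3$ of degree $d$ on $H^2$; it multiplies $H^{2j}$ by $d^j$. Precomposing successively with $\psi_2,\psi_{12},\psi_2$ kills the three obstructions to a null-homotopy. Hence $\mathcal H^{48}\oplus\RR^2$ is fibre homotopically trivial.

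Choose a multiple $a$ of $96$ with $a^2=p_1(M)-p_1(M')$ in $\ZZ_r$. Pull the trivialization back along $\psi_{a/48}$ and along the map $M\to\CP^3$ representing $u$. This gives a trivialization $\varphi$ of the sphere bundle of $L_a\oplus\RR^2$, and $\omega([\varphi])=0$ because $a/48$ is even. The class $q=q(f)+[\varphi]$ has $\omega(q)=0$ and $p_1(q)=p_1(M')-p_1(M)+a^2=0$. As $48$ is a unit in $\ZZ_r$, Lemma~\ref{ni} gives $q=0$. Now apply (S2) and (S3).
\end{proof}

\begin{proposition}\label{six}
Let $\xi$ be a real vector bundle of rank $k\ge6$ over $M$, and let $M'$ be homotopy equivalent to $M$. Then the total space of $\xi$ is diffeomorphic to that of a bundle $L_a\oplus L_b\oplus L_c\oplus\RR^{k-6}$ over $M'$.
\end{proposition}

\begin{proof}
We begin as in \cite{Bel}. By Haefliger's theorem \cite{Ha}, a homotopy equivalence from a closed $n$-manifold to an $m$-manifold is homotopic to an embedding if $2m\ge3(n+1)$. So by (S4), the total space of $\xi$ is that of a rank $k$ bundle $\xi'$ over $M'$.

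Stably, $\xi'$ is determined by $w_2$ and $p_1$ \cite[\S2]{GZ}. Every element of $\ZZ_r$ has the form $a^2+b^2+c^2$: solve modulo each prime factor with $c=1$ and apply Hensel's lemma. Replacing $a$ by $a+r$ changes the parity of $a+b+c$. Hence $\xi'$ is stably isomorphic to a bundle of the stated form. Up to homotopy, $M'$ is a $5$-complex with one $7$-cell attached. The two bundles are isomorphic over the $5$-complex since $k>5$, and the isomorphism extends since $\pi_6(SO(k))=0$.
\end{proof}

\begin{proposition}\label{three}
If vector bundles of rank $\le3$ over $M$ and $M'$ have diffeomorphic total spaces, then $M'$ is the connected sum of $M$ with a homotopy sphere.
\end{proposition}

\begin{proof}
Adding trivial summands, we may assume that the rank is three. By (S4) the disk bundles are diffeomorphic. Up to homotopy, the inclusion of the boundary of a disk bundle is the projection of the sphere bundle. So the diffeomorphism is homotopic to a map as in (S2), and $q(f)+[\varphi]=0$. By (S3) it suffices to show $[\varphi]=0$.

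Let $F=SG_3/SO(3)=SF_2/SO(2)$. This space is simply connected. For $i\ge2$ the map $SF_2\to SG_3\to F$ identifies $\pi_i(F)$ with $\pi_i(SF_2)=\pi_{i+2}(\Sp^2)$. Thus $\pi_2(F)=\ZZ_2$, $\pi_3(F)=\ZZ_2$ and $\pi_4(F)=\ZZ_{12}$. If $x$ generates $\pi_2(F)$ and $\eta$ denotes Hopf maps, then $x\eta\neq0$ and $x\eta^2\ne0$ \cite[Ch.~V]{To}.

Let $Y$ be the homotopy pullback of $BSO(3)\to BSG_3\leftarrow BSO(3)$. It fibres over $BSO(3)$ with fibre $F$, and the diagonal is a section. The class $[\varphi]$ factors as a map $\sigma\colon M\to Y$ followed by a map $Y\to G/O$ that is null-homotopic on the diagonal. Since $H^j(F;\ZZ[\frac12])=0$ for $0<j\le4$, restriction to the diagonal is injective on $H^4(Y;\ZZ[\frac12])$. Hence $\ell([\varphi])=0$.

Let $\iota$ generate $\pi_2(M)$, and let $\sigma_0$ be the projection of $\sigma$ to the diagonal. Write $\sigma\iota=\sigma_0\iota+y$ with $y\in\pi_2(F)$. As $\pi_4(M)=0$, composing with $\eta^2$ gives
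\[
0=y\eta^2+[\sigma_0\iota,y]\,\eta .
\]
The group $SO(3)$ acts on $F$ by conjugation. So the Whitehead product is, up to sign, the image of the Samelson product in $SG_3$ of an element of $\pi_1(SO(3))$ with a lift of $y$. This Samelson product has finite order, and it vanishes in the homotopy commutative monoid $SG$. The torsion of $\pi_3(SG_3)=\pi_3(SO(3))\oplus\pi_3(SF_2)$ injects into $\pi_3(SG)$, since its generator maps to $\eta^3\ne0$. So the product is zero. It follows that $y\eta^2=0$, hence $y=0$ and $\omega([\varphi])=0$. Lemma~\ref{ni} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~C]
All souls of $N$ are homotopy equivalent to the Eschenburg space. Finiteness follows from Lemma~\ref{ni} and (S3), as there are only finitely many homotopy $7$-spheres. The second claim is Proposition~\ref{three}.
\end{proof}

\section{Eschenburg spaces}\label{esch}

Let $k,l\in\ZZ^3$ have equal sums. The Eschenburg space $M(k,l)$ is the quotient of $SU(3)$ by the action $z\cdot A=\diag(z^{k_i})\,A\,\diag(z^{-l_i})$, provided that this action is free. Write $\sigma_i$ for the elementary symmetric polynomials, and put
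\[
r=|\sigma_2(k)-\sigma_2(l)|,\qquad s=\sigma_3(k)-\sigma_3(l).
\]
We need the following results of Eschenburg and Kruggel, as stated in \cite[\S\S1--2]{CEZ} and \cite[\S\S1--2]{EZ}.
\begin{enumerate}
\item[(E1)] The action is free unless $k$ is congruent to a permutation of $l$ modulo some prime. In particular, it is free if $\gcd(r,s)=1$.
\item[(E2)] If no $k_i$ lies in $[\min l_j,\max l_j]$, then an invariant non-negatively curved metric on $SU(3)$ induces positive curvature on $M(k,l)$.
\item[(E3)] $H^4=\ZZ_r$, the linking number of $u^2$ is $\pm s^{-1}/r$, and $p_1=2\sigma_1(l)^2-6\sigma_2(l)\in\ZZ_r$. The class $p_1$ is a homeomorphism invariant.
\item[(E4)] The oriented homotopy type is determined by $r$, the linking number, and $2rs_2\in\mathbb Q/\ZZ$, where $s_2$ is the second Kreck--Stolz invariant.
\end{enumerate}
By definition, $s_2=\frac1{24}z^2(z^2-\frac12p_1)$, evaluated on a spin coboundary to which $u$ extends as a class $z$. The class $\frac12p_1$ is integral, and $rz^2$ lifts to a relative class. Hence $24rs_2=0$. So \emph{Eschenburg spaces with given $r$ and $s$ fall into at most twelve homotopy types}.

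To find many spaces with the same $r$ and $s$, we clear denominators on an elliptic curve, as one does for sums of two cubes \cite{Si}.

\begin{lemma}\label{curve}
For every $n$ there are an integer $m\ne0$ and $n$ integer triples $(x_j,y_j,z_j)$ with sum $0$ and product $m$ such that the integers $c_j=\frac12(x_j^2+y_j^2+z_j^2)$ are distinct.
\end{lemma}

\begin{proof}
The point $(-2,1)$ on $Y^2=X^3+9$ has double $(40,-253)$. Since $253^2$ does not divide the discriminant, the point has infinite order by the Nagell--Lutz theorem. Each rational point with $X\ne0$ gives a triple
\[
\bigl((Y-3)/X,\ -(Y+3)/X,\ 6/X\bigr)
\]
with sum $0$ and product $-6$. The entries of such a triple are the roots of $T^3-cT+6$, where $c$ is half the sum of their squares. So infinitely many values of $c$ occur. Choose $n$ of them, and multiply the triples by a common denominator.
\end{proof}

\begin{proposition}\label{family}
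For triples as in Lemma~\ref{curve} and any prime $d>\max(|m|,2c_1,\dots,2c_n)$, the spaces
\[
M_j=M\bigl((c_j+d,\ 0,\ c_j-d),\ (x_j^2,\ y_j^2,\ z_j^2)\bigr)
\]
are positively curved Eschenburg spaces with $r=d^2$, $s=-m^2$ and $p_1=2c_j^2$. They are pairwise non-homeomorphic and fall into at most twelve homotopy types.
\end{proposition}

\begin{proof}
Drop the index $j$. From $x+y+z=0$ we get $xy+yz+zx=-c$. So the symmetric functions of $l$ are $2c,\ c^2,\ m^2$, while those of $k$ are $2c,\ c^2-d^2,\ 0$. This gives $r$, $s$ and $p_1$, and (E1) applies. The entries of $l$ lie strictly between $0$ and $2c$, so (E2) applies. The numbers $2c_j^2$ are distinct and lie between $0$ and $d^2$, so (E3) distinguishes the $M_j$.
\end{proof}

As $n$ is arbitrary, this proves Theorem~B.

\section{Proof of Theorem A}\label{proofA}

Suppose that a compact group $K$ acts freely and isometrically on a closed non-negatively curved manifold $P$, and orthogonally on $\RR^k$. Then $(P\times\RR^k)/K$ is non-negatively curved with soul $P/K$. In particular, over a space as in (E2), every sum of complex line bundles and a trivial bundle has a metric whose soul is the positively curved base \cite[\S3]{GZ}.

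Take $24n$ triples as in Lemma~\ref{curve}. By Dirichlet's theorem there is a prime
\[
d\equiv1\mod 8\prod_{i<j}|c_i^2-c_j^2|
\]
that is large enough for Proposition~\ref{family}. By quadratic reciprocity, $-1$, $2$ and all prime factors of the product are squares modulo $d$. Hence every difference $p_1(M_i)-p_1(M_j)=2(c_i^2-c_j^2)$ is a square modulo $d^2$.

At least $2n$ of the $M_j$ admit homotopy equivalences $f_j$ to one fixed space. For at least $n$ of these, say $M_1,\dots,M_n$, the classes $\omega(q(f_j))$ agree. Put $M=M_1$. By (S1), the maps $f_1^{-1}f_j\colon M_j\to M$ satisfy the hypotheses of Proposition~\ref{four}. So each $M_j$ is a positively curved soul of $M\times\RR^4$, and hence of $M\times\RR^k$ for all $k\ge4$. By Proposition~\ref{six}, it is also a positively curved soul of the total space of any bundle of rank $\ge6$ over $M$. This proves Theorems A$'$ and~A.\qed

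\section{Positive curvature on nine-manifolds}\label{nine}

Let $P=\Sp^5\times\Sp^5$, and let $\TT$ be the $2$-torus acting by scalars on the two factors. Let $\Gamma\subset\TT$ be the circle with $P/\Gamma=M_{a,b}$, and let $V$ be its action field. The field $U=(ip,iq)$ generates a second circle in $\TT$. We write $\langle y,z\rangle=z^*y$, and $K$ denotes unnormalized sectional curvature.

\subsection{A non-negatively curved metric}
Let $g_0$ be the product of the unit round metrics. Let $U(3)$ act diagonally on $P$, and give it the metric $\frac12\re\operatorname{tr}(AB^*)$. Let $g$ be the Cheeger deformation \cite{Ch}, that is, the metric making the action map $(P,g_0)\times U(3)\to(P,g)$ a Riemannian submersion. It is invariant under $U(3)$ and $\TT$.

For $v=(v_1,v_2)\in TP$, let $\mu(v)\in\mathfrak u(3)$ be dual to the functional that pairs $v$ with action fields using $g_0$. The vector $(v,\mu(v))$ is horizontal. Its image $\hat v$ satisfies $g(\hat v,\cdot)=g_0(v,\cdot)$, and O'Neill's formula gives
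\begin{equation}\label{oneill}
K_g(\hat v,\hat w)\ge|v_1\wedge w_1|^2+|v_2\wedge w_2|^2+\tfrac14|[\mu(v),\mu(w)]|^2 .
\end{equation}

Let $X,Y\in\CC^3$ be unit vectors with $\langle X,p\rangle=\langle Y,q\rangle=0$. Then $A=\mu(X,0)=Xp^*-pX^*$ and $B=\mu(0,Y)=Yq^*-qY^*$ both have eigenvalues $i,-i,0$. If they commute, then $(e^{xA}p,e^{yB}q,e^{xA+yB})$ is a horizontal totally geodesic flat torus. Its image
\[
(x,y)\longmapsto(e^{2xA+yB}p,\ e^{xA+2yB}q)
\]
is an immersed totally geodesic flat torus in $(P,g)$, orthogonal to the $\TT$-orbits. We call these tori \emph{flats}. Let $Z$ be the compact set of their tangent planes, and let $\rho$ be the distance to $Z$ in the Grassmann bundle.

\begin{lemma}\label{clean}
There is a constant $C$ such that all $g$-orthonormal pairs $X_1,X_2$ satisfy
\[
\rho(X_1\wedge X_2)^2\le C\bigl(K_g(X_1,X_2)+g(X_1,V)^2+g(X_2,V)^2\bigr).
\]
\end{lemma}

\begin{proof}
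Call the bracket $\delta^2$; we may assume it is small. Span the plane by $\hat v,\hat w$, where $v,w$ are $g_0$-orthonormal, $v_1\perp w_1$ and $|v_1|\ge|w_1|$. Then $v_2\perp w_2$ as well, so \eqref{oneill} gives $|v_1||w_1|+|v_2||w_2|=O(\delta)$. Hence $w_1$ and $v_2$ are $O(\delta)$. Since $a,b\ne0$, so are $g_0(v_1,ip)$ and $g_0(w_2,iq)$. Thus $v,w$ are $O(\delta)$-close to vectors $(X,0),(0,Y)$ as above, and $[A,B]=O(\delta)$.

As $A$ has distinct eigenvalues, $B$ is $O(\delta)$-close to a conjugate of itself that commutes with $A$. This conjugate has the form $kBk^{-1}$ with $k=1+O(\delta)$. Replacing $(q,Y)$ by $(kq,kY)$ gives a plane in $Z$.
\end{proof}

There are two types of flats. \emph{Type I} has $B=\pm A$. Write
\begin{equation}\label{coordI}
(p,q)=\bigl(u,\ c(\cos\tau\,u+\sin\tau\,v)\bigr),\qquad 0\le\tau\le\pi/2,
\end{equation}
where $(u,v)$ is a unitary $2$-frame and $|c|=1$. These parameters are unique when $0<\tau<\pi/2$. All type I planes arise by varying $\tau$ and rotating $(u,v)$ through an angle $x$, and $(x,\tau)$ are affine coordinates on the flats.

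For \emph{type II}, after changing the signs of $X$ and $Y$, there is a unitary basis with $A=i(e_1e_1^*-e_2e_2^*)$, $B=i(e_3e_3^*-e_2e_2^*)$ and
\[
p=(e_1-e_2)/\sqrt2,\qquad q=c(e_3-e_2)/\sqrt2 .
\]
So the type II planes are parametrized by $\hat Z=U(3)\times S^1$, and they lie over the hypersurface $W=\{\tau=\pi/3\}$. Put $n=(e_1+e_2+e_3)/\sqrt3$, a unit vector orthogonal to $p$ and $q$. Here $v=(2e_3-e_1-e_2)/\sqrt6$, and we put $v'=(2e_1-e_2-e_3)/\sqrt6$. Then
\begin{equation}\label{XY}
X=i(\sqrt2\,n-v)/\sqrt3,\qquad Y=ic(\sqrt2\,n-v')/\sqrt3 .
\end{equation}
Modulo the $\TT$-directions, $\partial_x\equiv(2X,\frac12Y)$ and $\partial_y\equiv(\frac12X,2Y)$. The type I plane at the same point is spanned by $(v,0)$ and $(0,cv')$.

\subsection{A criterion for positivity}
For a symmetric $2$-tensor $h$ restricted to a flat, define in affine coordinates
\begin{gather*}
\Cod h=(\partial_2h_{11}-\partial_1h_{12},\ \partial_2h_{12}-\partial_1h_{22}),\qquad \Disc h=h_{12}^2-h_{11}h_{22},\\
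\Lin h=\partial_1\partial_2h_{12}-\tfrac12\partial_2^2h_{11}-\tfrac12\partial_1^2h_{22}.
\end{gather*}
An affine change of coordinates multiplies $\Disc$ and $\Lin$ by the same positive factor. If $\Cod h=0$, then $\Lin h=0$. Since flats are totally geodesic, $\Lin h$ is the first variation of $K_g(\partial_1,\partial_2)$ in the direction $h$.

Let $\nu(X_1)\in\mathfrak{so}(3)$ be dual to the functional that pairs $X_1$ with action fields of $SO(3)\subset U(3)$ using $g$. For a plane with orthonormal basis $X_1,X_2$, put $J=|[\nu(X_1),\nu(X_2)]|$. On planes in $Z$, this is a constant multiple of $|[\re A,\re B]|$. In particular $J=0$ on type~I.

\begin{proposition}\label{criterion}
Suppose that $h$ and $k$ are $\Gamma$-invariant symmetric $2$-tensors on $P$ such that, on $Z$ and in orthonormal coordinates,
\begin{enumerate}
\item[(i)] $\Lin h$ and $\Cod\Lie_Eh$ are $O(J^{3/2})$ for each $E\in\mathfrak{so}(3)\oplus\RR U$;
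\item[(ii)] $\frac14\Disc\Lie_Uh+\Lin k>0$ wherever $J=0$.
\end{enumerate}
Then $M_{a,b}$ admits a metric of positive sectional curvature.
\end{proposition}

\begin{proof}
For small $\varepsilon>0$ put
\[
\kappa=\varepsilon^{10},\qquad t=\varepsilon^{-18},\qquad s=\varepsilon^{37},\qquad\gamma=g+sh+s^2tk .
\]
All constants below are independent of $\varepsilon$. Let $H=SO(3)\times S^1$ act on $P$, with the circle generated by $U$. Let $Q$ be the bi-invariant metric on $H$ obtained by scaling the standard metrics of the factors by $\kappa^{-1}$ and $t^{-1}$. Give $P\times H$ the metric that equals $l^*\gamma+Q$ at points with second coordinate $l$.

Although $\gamma$ is not $H$-invariant, the action $m\cdot(x,l)=(mx,lm^{-1})$ of $H$ is isometric. Together with $\Gamma$ it gives a free isometric action with quotient $M_{a,b}$. It suffices to show that horizontal planes at points $(x,1)$ have positive curvature.

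Such a plane has a basis $(X_j,\xi_j)$, $j=1,2$, where $X_1,X_2$ are $g$-orthonormal and
\[
\gamma(X_j,V)=0,\qquad \xi_j=\bigl(\kappa\,(\nu(X_j)+O(s)),\ t\,\gamma(X_j,U)\bigr).
\]
Evaluate $\rho$ and $J$ on $X_1\wedge X_2$, and put $\lambda=\kappa+t\rho$. Since $Z$ is orthogonal to $U$ and $ts\le\kappa$, we have $\xi_j=O(\lambda)$ in a fixed norm.

We regard $\Lin$, $\Disc$ and $\Cod$ as defined on all orthonormal pairs, through the first variation of curvature, the determinant, and the covariant derivative of $g$. Comparing with a nearest plane in $Z$ shows that the quantities in (i) are $O(\rho+J^{3/2})$. By compactness, the quantity in (ii) is at least $C^{-1}-C(\rho+J)$.

The curvature of the plane is a sum of five contributions.
\begin{enumerate}
\item The intrinsic curvature of the slice $P\times\{1\}$ is $K_g+s\Lin h+s^2t\Lin k+O(s^2)$. As $g(X_j,V)=O(s)$, Lemma~\ref{clean} gives $K_g\ge C^{-1}\rho^2-Cs^2$.
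\item The slice has second fundamental form $-\frac12\Lie_\xi\gamma$ in the direction $\xi$. So the Gauss equation adds $\frac14s^2t\Disc\Lie_Uh+O(s^2+s^3t^2)$.
\item By the Codazzi equation, the terms with one argument tangent to $H$ are bounded by the Codazzi expressions of $\Lie_{\xi_j}\gamma$, taken with respect to $\gamma$. They are $O\bigl(s\lambda(\rho+J^{3/2}+st)\bigr)$.
\item Exponential coordinates on $H$ are normal coordinates for $Q$ and do not depend on $\varepsilon$. In them, the terms with two arguments tangent to $H$ are linear in second and quadratic in first $H$-derivatives of $l^*\gamma$, with bounded coefficients. These derivatives are $O(s)$, so the terms are $O(s\lambda^2)$.
\item Since $\{x\}\times H$ is totally geodesic, the terms with three arguments tangent to $H$ vanish. The remaining term is $K_Q(\xi_1,\xi_2)\ge\frac18\kappa^3J^2-Cs^2$.
\end{enumerate}
The bound in (3) is $O(s\lambda^2+s\rho+sJ^{3/2}+s^3t^2)$. Put $\Sigma=\rho^2+\kappa^3J^2+s^2t=\rho^2+\varepsilon^{30}J^2+\varepsilon^{56}$. The curvature is therefore at least
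\[
C^{-1}\Sigma-C\bigl(s^2+s^3t^2+s\rho+s^2t(\rho+J)+s\lambda^2+sJ^{3/2}\bigr).
\]
The first four error terms are $O(\varepsilon^9\Sigma)$. For the last two,
\[
s\lambda^2\le2\varepsilon^{57}+2\varepsilon\rho^2\le2\varepsilon\Sigma,\qquad
sJ^{3/2}=\varepsilon^{1/2}(\varepsilon^{30}J^2)^{3/4}(\varepsilon^{56})^{1/4}\le\varepsilon^{1/2}\Sigma .
\]
So the curvature is positive for small $\varepsilon$.
\end{proof}

We will construct $S=\Lie_Uh$ and $k$ separately for the two types of flats.

\subsection{Flats of type I}
A \emph{Legendrian circle} in $\Sp^5$ is a curve $x\mapsto\cos x\,u+\sin x\,v$, where $(u,v)$ is a unitary frame. A function on $\Sp^5$ has \emph{weight} $j$ if scalar multiplication by $z\in S^1$ multiplies it by $z^j$.

\begin{lemma}\label{circles}
For every $N\ge1$ there are real polynomials $\alpha,\beta$ on $\Sp^5$, with all weights in $N\ZZ\setminus\{0\}$, whose means over a Legendrian circle never both vanish.
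\end{lemma}

\begin{proof}
By uniform approximation it suffices to find smooth $\ZZ_N$-invariant functions with mean zero on all Hopf circles. For small $r$, choose a maximal family of Hopf circles at mutual distance at least $r/2$, and one $\ZZ_N$-orbit on each. Let $\Omega_j$ be the union, over all chosen points $z$, of the sets
\[
\{y\in\Sp^5:\ |y-z|<jr,\ |\im\langle y,z\rangle|<j^2r^2\}.
\]
Every Hopf circle meets $\Omega_1$. It meets only boundedly many of the sets forming $\Omega_3$, so it meets $\Omega_3$ in measure $O(r^2)$. Along a Legendrian circle $y(x)$ we have $\langle y',y\rangle=0$, and hence $|\frac d{dx}\im\langle y,z\rangle|\le|y-z|$. So a Legendrian circle that meets $\Omega_1$ contains an arc of length $2r$ in $\Omega_2$.

Choose $\ZZ_N$-invariant functions $\phi,\psi\ge0$ as follows. The function $\phi$ vanishes outside $\Omega_1$ and has mean $1$ on every Hopf circle. The function $\psi\le1$ equals $1$ on $\Omega_2$ and vanishes outside $\Omega_3$. Put $\alpha=1-\phi$, and let $\beta$ be $\psi$ minus its Hopf mean. If $\alpha$ has mean zero on a Legendrian circle, then the circle meets $\Omega_1$. So the mean of $\beta$ on it is at least $r/\pi-O(r^2)>0$.
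\end{proof}

\begin{proposition}\label{propI}
There are $\Gamma$-invariant tensors $S,k$ on $P$ that vanish on type II planes, such that $S$ has mean zero under the flow of $U$, and such that $\Cod S=0$ and $\frac14\Disc S+\Lin k>0$ on all type I flats.
\end{proposition}

\begin{proof}
We use the parameters \eqref{coordI}. A bar denotes the mean over $x$, and $\Hess$ is the Hessian along the flats.

\emph{Step 1: boundary data.} Take $\alpha,\beta$ from Lemma~\ref{circles} with $N=2(a+b)$. Write $\alpha=\sum_{m\ne0}\alpha_m$, where $\alpha_m$ has weight $mN$. The group $U(2)$ acts on frames $(u,v)$ from the right, and the polynomial $\alpha_m(u)$ has weight $(mN,0)$ for its diagonal torus. We claim that some polynomial $\alpha'_m(u,v)$ of weight $(2mb,2ma)$ has the same mean over $SO(2)$.

It suffices to check this in an irreducible summand $\operatorname{Sym}^j\otimes\det^l$. If the weight $(mN,0)$ occurs there, so does $(2mb,2ma)$, which lies between it and $(0,mN)$. The weight vectors are monomials in two variables. The $SO(2)$-invariants have dimension at most one, and a monomial has non-zero mean exactly when both exponents are even. The exponents for our two weights have the same parities. This proves the claim.

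Choose $\alpha'_{-m}$ conjugate to $\alpha'_m$, and put
\[
\alpha^0=\sum c^{2ma}\alpha_m(u),\qquad\alpha^1=\sum\alpha'_m(u,cv).
\]
These functions are real, are $\Gamma$-invariant, and have $U$-mean zero. They have the same $x$-mean $\bar\alpha$. It is the mean of $\alpha$ over the Legendrian circle of $(zu,zv)$, where $z^{a+b}=c^a$. Define $\beta^0,\beta^1,\bar\beta$ in the same way. Then $\bar\alpha^2+\bar\beta^2>0$ everywhere.

\emph{Step 2: the tensor $S$.} For $i=0,1$, let $\phi_i$ and $f_i$ be the functions with $x$-mean zero that satisfy $\partial_x^2\phi_i=\alpha^i-\bar\alpha$ and $\partial_xf_i=\beta^i-\bar\beta$. Put $\tau_0=\tau$ and $\tau_1=\tau-\pi/2$. Let $\chi_0(\tau)+\chi_1(\tau)=1$, with $\chi_i=1$ near $\tau_i=0$. Put $\phi=\sum\chi_i\phi_i$ and $f=\sum\chi_i\tau_if_i$. Let $\chi(\tau)\ge0$ be a non-zero bump function supported in $(0,\pi/2)$. For large $\Lambda$, define
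\[
S=\Lambda^{-1}(\bar\alpha\,dx^2+\Hess\phi)+(2\bar\beta\,dx\,d\tau+\Hess f)-\Lambda\bar\alpha\chi\,d\tau^2 .
\]
Each summand has $\Cod=0$. Near $\tau_i=0$,
\begin{equation}\label{ends}
S=(\Lambda^{-1}\alpha^i+\tau_i\partial_x\beta^i)\,dx^2+2\beta^i\,dx\,d\tau .
\end{equation}
Put $\Phi=\frac14\Disc S$. Integrating by parts in $x$ gives
\[
4\bar\Phi=\bar\beta^2+\chi\bar\alpha^2+\tfrac12\partial_\tau^2\,\overline{(\partial_xf)^2}+O(\Lambda^{-1}).
\]
Since $f$ vanishes at both ends, the third term integrates to zero against every affine function of $\tau$. Fix $\Lambda$ so large that $\bar\Phi$ has positive integral against both $\tau$ and $\pi/2-\tau$.

\emph{Step 3: the tensor $k$.} The same two integrals of $\bar\Phi-e$ are positive for a small constant $e>0$. Let $k_+$ solve $\partial_\tau^2k_+=2(\bar\Phi-e)$ with $k_+=0$ at both ends. The two integrals show that $k_+$ has strictly negative inward derivative at both ends. Put $\delta=\min(\tau,\pi/2-\tau)$ and $k_-=-e'-C\delta^2$, where $C>\sup|\Phi|$. For suitable small $\delta_0,e'>0$, we have $k_-<k_+$ at $\delta=0$ and $k_+<k_-$ at $\delta=\delta_0$.

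Let $k_{11}=k_+$ for $\delta\ge\delta_0$. For $\delta\le\delta_0$, let $k_{11}$ be the regularized minimum of $k_+$ and $k_-$, obtained by convolving $\min$ with a narrow symmetric bump. The regularized minimum is concave, and its two partial derivatives are non-negative with sum one. So $k_{11}$ inherits from $k_\pm$ the inequality $\bar\Phi-\frac12\partial_\tau^2k_{11}>0$.

Near the ends we have $k_{11}=k_-$. Choose $\chi'(\tau)\in[0,1]$ that vanishes near the ends and differs from $1$ only in this region. Solve $\partial_x^2k_{22}=2\chi'(\Phi-\bar\Phi)$ with $\bar k_{22}=0$, and put $k=k_{11}dx^2+k_{22}d\tau^2$. Then
\[
\Phi+\Lin k=\chi'\bar\Phi+(1-\chi')\Phi-\tfrac12\partial_\tau^2k_{11}>0 .
\]

\emph{Step 4: extension to $P$.} For $0<\tau<\pi/2$, interpret $dx$ as $\re\langle du,v\rangle$. By \eqref{XY}, this form and $d\tau$ vanish on type II planes.

Near $\tau=0$, the quantities $u$, $c$ and $\tau v$ are smooth on $P$. So are $\alpha^0$, $\beta^0$, $\delta^2$, and the derivative $\tau\partial_x\beta^0$ of $\beta^0$ in the direction $\tau v$. On type I flats, $dx^2=|du|^2$ and $dx\,d\tau=\re\langle du,d(\tau v)\rangle$.

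Near $\tau=\pi/2$, the quantities $u$, $\tilde v=cv$ and $\zeta=c\tau_1$ are smooth on $P$. So are $\alpha^1$, $\beta^1$, $\delta^2$ and $\tau_1\partial_x\beta^1$, because $\tau_1\partial_x(u,\tilde v)=(\zeta^*\tilde v,-\zeta u)$, where $\zeta^*$ is the complex conjugate. On type I flats, $dx^2=|du|^2$ and $dx\,d\tau=\re(\langle\tilde v,du\rangle\,d\zeta^*)$.

By \eqref{ends}, $S$ and $k$ therefore extend smoothly near both ends. All the quadratic forms used are $\TT$-invariant. Patch the three extensions with a partition of unity in $\tau$, using only the first one near $\tau=\pi/3$.
\end{proof}

\subsection{Flats of type II}\label{typeII}
The space $\hat Z$ is a principal $T^4$-bundle over the flag manifold, and the flats together with $\TT$ generate $T^4$. The fibre of $\hat Z\to W$ is the circle of choices of $n$. Locally write $n=wn_0$ with $|w|=1$. Then
\[
e_j=u_j+wn_0/\sqrt3,
\]
where $u_j$ is the projection of $e_j$ to $\operatorname{span}_\CC(p,q)$ and $u_1+u_2+u_3=0$.

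Write $y\cdot z=y^{\mathsf T}z$. The symmetric unitary matrix $N_{ij}=e_i\cdot e_j$ has entries of degree at most two in $w$. The function
\[
\Delta=N_{12}N_{13}N_{23}/\det N
\]
is invariant under $T^4$ and $SO(3)$. Let $W_\RR\subset W$ be the compact set where $p$ and $q$ are both complex multiples of real vectors.

\begin{lemma}\label{zeros}
\begin{enumerate}
\item[(a)] $|N_{12}N_{13}|=O(J)$ and $|\Delta|=O(J^{3/2})$.
\item[(b)] No $N_{ij}$ with $i\ne j$ vanishes identically in $w$.
\item[(c)] Over $W\setminus W_\RR$, the polynomial $N_{12}N_{13}N_{23}$ has at most five zeros on $|w|=1$, counted with multiplicity.
\item[(d)] Each type II flat meets $W_\RR$ in a finite set.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The matrices $m_j=\re(ie_je_j^*)\in\mathfrak{so}(3)$ sum to zero and have inner products $\frac14(\delta_{ij}-|N_{ij}|^2)$. We have $[\re A,\re B]=-3[m_1,m_2]$. Computing the Gram determinant of $m_1,m_2$ shows that $J^2$ is a constant multiple of
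\[
|N_{12}N_{13}|^2+|N_{12}N_{23}|^2+|N_{13}N_{23}|^2 .
\]
Both bounds follow.

(b) Suppose $N_{12}\equiv0$. Orthogonality of the rows gives, say, $N_{13}\equiv0$. Then $|N_{11}|=1$ on the unit circle, so $N_{11}$ is a monomial with a coefficient of modulus one. But its coefficients have moduli at most $2/3$, $2\sqrt2/3$ and $1/3$.

(c) Put $b_0=n_0\cdot n_0$, and $b_k=u_i\cdot u_j$ for $\{i,j,k\}=\{1,2,3\}$. In a unitary basis ending with $n_0$, the matrix of the bilinear product is unitary with corner entry $b_0$. So its complementary $2\times2$ block has squared norm $1+|b_0|^2$. Since $\sum u_ju_j^*$ is the projection onto $\operatorname{span}_\CC(p,q)$, this squared norm is $\sum_{i,j}|u_i\cdot u_j|^2$. Using $u_i\cdot u_i=-b_j-b_k$, we obtain
\[
3(|b_1|^2+|b_2|^2+|b_3|^2)+|b_1+b_2+b_3|^2=1+|b_0|^2 .
\]
If there are six zeros on the circle, each factor has constant and leading coefficients of equal modulus. That is, $|b_k|=|b_0|/3\le1/3$ for $k=1,2,3$. Then $|b_1+b_2+b_3|=1$, so $b_1=b_2=b_3$ has modulus $1/3$. The three numbers $u_i\cdot u_i$ are then equal and have modulus $2/3=|u_i|^2$. So the $u_i$ are real up to a common phase, and $(p,q)\in W_\RR$.

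(d) At a point of $W_\RR$ we may use $\TT$ to assume that $p,q,c,v,v'$ are real. By \eqref{XY}, neither $X$ nor $Y$ projects to a vector tangent to $\mathbb{RP}^2$. So the point is isolated in its flat.
\end{proof}

\begin{lemma}\label{interp}
Let $T$ be a smooth $\Gamma$-invariant field of symmetric forms on the tangent planes of the flats in $\hat Z$.
\begin{enumerate}
\item[(a)] There is a $\Gamma$-invariant tensor on $P$ that vanishes on type I planes and agrees with $T$ on the type II planes with $J=0$.
\item[(b)] If $T$ vanishes near the preimage of $W_\RR$, the tensor can be chosen to equal $T+\re(\Delta T')$ on $\hat Z$, for some smooth complex $T'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the forms $\re\langle dp,iv\rangle$, $\langle dp,n_0\rangle$, $\re\langle dq,icv'\rangle$ and $\langle dq,cn_0\rangle$ along $W$. They vanish on the type I plane and on the $\TT$-directions. By \eqref{XY}, on the type II plane with parameter $w$ they are non-zero constant multiples of $dx'$, $w\,dx'$, $dy'$ and $w\,dy'$, for suitable affine coordinates $x',y'$. Products of these forms and their conjugates therefore realize every $T$ whose coefficients are trigonometric polynomials of degree at most two in $w$.

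Let $\Pi=N_{12}N_{13}$ in case (a), and $\Pi=N_{12}N_{13}N_{23}$ in case (b). Fix a point of $W$, outside $W_\RR$ in case (b). By Lemma~\ref{zeros}, $\Pi$ has $j\le5$ zeros on the circle over this point. We claim that, over a neighbourhood, every smooth function $f$ is congruent modulo $\Pi$ to a combination of $w^{-2},\dots,w^2$ with smooth coefficients.

By Malgrange's division theorem \cite[Thm~7.5.6]{Ho}, near a zero of order $i$ the function $f$ is congruent to a polynomial of degree $<i$ in the angle, with smooth coefficients. Collect these coefficients, for all zeros, into a $\CC^j$-valued function $R(f)$ on the base. At the fixed point, $R(f)$ records the jets of $f$ at the zeros. So by Hermite interpolation $R(w^{-2}),\dots,R(w^2)$ span $\CC^j$ there, and hence nearby. Express $R(f)$ smoothly in terms of them, and subtract the corresponding combination from $f$. The difference is divisible by $\Pi$ near each zero, hence everywhere. This proves the claim.

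Apply the claim to the coefficients of $T$ and take real parts. In case (b), use the zero tensor near $W_\RR$. Patch with a partition of unity on $W$. The type I planes form a smooth distribution near $W$, so the result extends to a tensor supported near $W$ that vanishes on them. Finally, average over $\Gamma$.
\end{proof}

\begin{proposition}\label{propII}
There are $\Gamma$-invariant tensors $S,k$ on $P$ that vanish on type I planes, such that $S$ has $U$-mean zero and the following holds on $\hat Z$. We have $S=T+\re(\Delta T')$ with $\Cod T=0$, and $\frac14\Disc S+\Lin k>0$ wherever $J=0$.
\end{proposition}

\begin{proof}
Dividing $\hat Z$ by the flats and by $\Gamma$ gives a principal circle bundle over the flag manifold, whose fibres are the $U$-orbits. On it, choose a function $\alpha$ with fibre mean zero that vanishes identically on no fibre. For example, take $\sum_{j\ge1}\chi_j\cos(j\theta_j)$, with a finite partition of unity $\chi_j$ and local fibre coordinates $\theta_j$. Put $\beta=1-\alpha^2/\langle\alpha^2\rangle$, where the brackets denote the fibre mean. Then
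\[
T_0=\alpha(dx^2-dy^2)+2\beta\,dx\,dy
\]
is constant on each flat, has $U$-mean zero, and satisfies $\Disc T_0=\alpha^2+\beta^2>0$.

For each of the three forms $\vartheta=dx^2,\,dx\,dy,\,dy^2$, there is a $\TT$-invariant function on $\hat Z$ whose Hessian along the flats equals $-\vartheta$ near the preimage of $W_\RR$. Indeed, by Lemma~\ref{zeros}(d) this preimage is finite in each fibre $T^4/\TT$, so one can prescribe a quadratic function near each of its points. The same function works in nearby fibres, and one patches over the flag manifold.

Combining these three functions with the coefficients of $T_0$ gives $T=T_0+\Hess f$. This field is $\Gamma$-invariant, has $U$-mean zero, and vanishes near the preimage of $W_\RR$. Let $S$ be the tensor from Lemma~\ref{interp}(b), minus its $U$-mean.

Integration by parts shows that $\Disc T$ has mean $\Disc T_0$ on each flat. So there is a unique smooth function $\psi$ on $\hat Z$, with mean zero on each flat, such that
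\[
\tfrac12(\partial_x^2+\partial_y^2)\psi=\tfrac14(\Disc T-\Disc T_0).
\]
Obtain $k$ from $\psi\,(dx^2+dy^2)$ by Lemma~\ref{interp}(a). The set $\{J=0\}$ is a union of flats, and $\Delta$ vanishes on it. On this set, $\frac14\Disc S+\Lin k=\frac14\Disc T_0>0$.
\end{proof}

\begin{proof}[Proof of Theorem~D]
Let $S$ and $k$ be the sums of the tensors from Propositions \ref{propI} and~\ref{propII}. Put
\[
h=\frac1{2\pi}\int_0^{2\pi}\theta\,(e^{i\theta})^*S\,d\theta,
\]
where $e^{i\theta}$ is the flow of $U$. Since $S$ has mean zero, $\Lie_Uh=S$. So condition (ii) of Proposition~\ref{criterion} holds.

The group $SO(3)$ and the flow of $U$ permute the flats of each type by affine maps, and they preserve $\Delta$. Moreover, $\Delta$ is constant along flats. Hence $\Lin h$ and $\Cod\Lie_Eh$ vanish on type I and are $O(|\Delta|)$ on type II. By Lemma~\ref{zeros}(a), condition (i) holds as well.
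\end{proof}

\section{Proof of Theorem E}\label{proofE}

The manifold $M_b=M_{1,b}$ is the sphere bundle of $\mathcal H^{\pm b}\otimes\CC^3$ over the first factor $\CP^2$. Hence $H^2(M_b)=\ZZ u$, $H^4(M_b)=\ZZ u^2$, $H^8(M_b)=0$ and
\[
p_1(M_b)=3(1+b^2)u^2 .
\]
By the topological invariance of rational Pontryagin classes, the $M_b$ are pairwise non-homeomorphic.

The bundle $U(3)\times_{U(1)\times U(2)}\mathfrak{su}(2)$ over $\CP^2$ has $p_1=c_1^2-4c_2=-3$, where $c_1,c_2$ are the Chern classes of the tautological quotient bundle. Let $\xi_b$ be the sum of a trivial line with its pullback along the second projection $M_b\to\CP^2$. This projection has degree $\pm b$ on $H^2$, so $p_1(\xi_b)=-3b^2u^2$. The total space of $\xi_b$ is
\[
N_b=\bigl(\Sp^5\times U(3)\times\mathfrak{su}(2)\bigr)/(\Gamma\times U(2))\ \times\ \RR .
\]
So $N_b$ is non-negatively curved with soul $M_b$, and $p_1(N_b)=3u^2$ for every $b$.

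We conclude with the finiteness argument of \cite[\S3]{BKS}. The groups $\pi_i(BSG_6)$ are finite for $i\le4$, so infinitely many $M_b$ are homotopy equivalent. The sphere bundles of the $\xi_b$ have sections, and all homotopy groups of $BSF_3$ are finite. So for infinitely many of these $b$, the disk bundles $D(\xi_b)$ are homotopy equivalent as pairs. These equivalences preserve rational Pontryagin classes, so their normal invariants take only finitely many values. By (S3), infinitely many $N_b$ are diffeomorphic. Their souls $M_b$ admit positively curved metrics by Theorem~D.\qed

\section{Moduli spaces of Riemannian metrics}\label{moduli}

Let $\mathcal M^u_{K\ge0}(N)$ be the moduli space of complete non-negatively curved metrics on $N$, with the topology of uniform smooth convergence. The diffeomorphism type of the soul is constant on its connected components \cite[Thm~1.5]{BKS}. So for every manifold $N$ in Theorem~A$'$, at least $n$ components of $\mathcal M^u_{K\ge0}(N)$ contain metrics with positively curved souls. In particular, the number of such components is unbounded among simply connected manifolds of dimension eleven.

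\end{document}
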